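# Finite-Size Spectra in the Kondo Problem without the Fusion Hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the finite-size spectrum of an impurity coupled to chiral electrons by an arbitrary local interaction with SU($N$)×U($k$) symmetry. Neither integrability nor infrared conformal invariance is assumed. At any coupling, the scaled spectrum is proved to converge to a finite sum of Kac-Moody fusion spectra, each with a phase shift and a decoupled multiplet. For the $k$-channel Kondo model with spin $S$, we prove that this sum is the single spectrum proposed by Affleck and Ludwig, at weak coupling if $4S\le k$ and at strong coupling if $4S\ge k$. Every $k$ and $S$ is thus covered on an interval of couplings.

## I. Introduction

Boundary conformal field theory (CFT) [1] gives a detailed account of quantum impurities at low energy. Affleck and Ludwig [2] applied it to the multi-channel Kondo problem [3]. They assumed that the finite-size spectrum (FSS) consists of Kac-Moody towers, obtained from those of free electrons by fusion with the impurity spin.

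Exact solutions have been the main analytic test of this assumption. Fujimoto, Kawakami and Yang [4] obtained the FSS of several impurity models from the Bethe ansatz. For the overscreened Kondo model they attached the spectrum of an RSOS model to the Bethe-ansatz result, and they treated only $p=k-2S=1$. Later work includes the bosonization solution of the anisotropic model with $k=2$, $S=1/2$ [5], Bethe-ansatz thermodynamics for SU($N$) [6], and perturbation theory at large $k$ [7]. Gaiotto, Lee and Wu [8] found infrared end points from a conjectured correspondence with differential equations. Ambrosino et al. [9] constrain such end points by functional relations, assuming that the limit is a topological defect. Once conformal invariance is granted, the symmetric defects have an algebraic description [10]. These approaches need a solvable model, an expansion parameter, or a conformal fixed point as input.

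In this paper we start from the Hamiltonian. We prove that the scaled FSS has a limit, and that the limit has the fusion form, for every symmetric local interaction. We then determine the fusion spin of the Kondo model with no restriction on $p$.

Sec. II states the results of CFT that we use. In Sec. III we derive the FSS of a general impurity. In Sec. IV we identify it for the multi-channel Kondo model. Sec. V gives a summary and the limits of the method.

## II. Boundary Conformal Field Theory

We consider $D=Nk$ species of electrons $\psi_A$, $A=(\sigma,l)$, with $N\ge2$ spin states and $k$ channels. They move with unit velocity on an antiperiodic ring $|x|<L/2$. The free Hamiltonian on the Fock space $F$ is $H_0=(2\pi/L)(L_0-D/24)$.

We regard $\mathfrak g=su(N)\oplus u(k)$ as a set of Hermitian $D\times D$ matrices, and put $\mathcal N[\xi]=\int dx:\!\psi^\dagger\xi(x)\psi\!:$. The currents $J_n(X)=\mathcal N[e^{-2\pi inx/L}X]$ satisfy

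$$[J_n(X),J_{n'}(X')]=J_{n+n'}([X,X'])+n\,\delta_{n+n',0}\,{\rm tr}XX', \tag{1}$$

and $L_0$ is their Sugawara operator. We use three known facts.

(i) A unitary representation of (1), graded by an energy that is bounded below and has finitely many levels below any bound, is a direct sum of irreducible highest-weight towers [11].

(ii) The Fock space decomposes as [12]

$$F=\bigoplus_{m,\mu}W_\mu\otimes U_{m,\mu}. \tag{2}$$

Here $m\in\mathbb Z$, and $W_\mu$ runs over all SU($N$)$_k$ towers of $N$-ality $m$ mod $N$. The $U_{m,\mu}$ are mutually inequivalent irreducible $u(k)$ towers of charge $m$.

(iii) For diagonal $w=u+v$, with $u\in su(N)$ and $v\in u(k)$, define the direct and crossed characters

$${\rm Tr}\,e^{-t(L_0-c/24+J_0(w)+{\rm tr}\,w^2/2)},\qquad {\rm Tr}\,q^{L_0-c/24}e^{-2\pi iJ_0(w)},\qquad q=e^{-4\pi^2/t}.$$

We call them $\chi_\mu(u),\tilde\chi_\mu(u)$ for $W_\mu$ and $\phi_{m,\mu}(v),\tilde\phi_{m,\mu}(v)$ for $U_{m,\mu}$. At fixed $t$, characters of distinct towers are linearly independent. The two characters of $F$ coincide. Moreover $\chi_\mu=\sum_\nu\mathsf S_{\mu\nu}\tilde\chi_\nu$, and the unitary matrix $\mathsf S$ diagonalizes the fusion coefficients $N_{\lambda\mu}^\nu$, with eigenvalues $\mathsf S_{\lambda\mu}/\mathsf S_{0\mu}$ [11].

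Fusion with $\lambda$ gives the space

$$F_\lambda=\bigoplus_{m,\mu,\nu}N_{\lambda\mu}^{\nu}\,W_\nu\otimes U_{m,\mu}. \tag{3}$$

By (iii), its direct character is

$$Z_\lambda(t,w)=\sum_{m,\mu}\frac{\mathsf S_{\lambda\mu}}{\mathsf S_{0\mu}}\,\tilde\chi_\mu(u)\,\tilde\phi_{m,\mu}(v). \tag{4}$$

The vacuum coefficient is the quantum dimension $d_\lambda=\mathsf S_{\lambda0}/\mathsf S_{00}\ge1$. A phase shift $\delta$ replaces the charge $m$ by $m-D\delta/\pi$. We denote the shifted space by $F_{\lambda,\delta}$. Its character is $Z_\lambda(t,w-\delta/\pi)$.

## III. Finite-Size Spectrum in the General Impurity Problem

The impurity has a finite-dimensional state space, which may include fermionic orbitals. It carries a unitary representation of SU($N$)×U($k$) with generators $X_{\rm imp}$. A *local operator* is a polynomial in impurity operators and in fields $\psi_A(f),\psi_A^\dagger(f)$ smeared with smooth functions supported in $|x|<a$. The Hamiltonian is

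$$H=H_0+V, \tag{5}$$

where $V$ is any invariant, self-adjoint local operator of even fermion parity. Anderson and Kondo models with smooth form factors of finite range belong to this class. We write $Z_0={\rm Tr}_Fe^{-\beta H_0}$ and $z(\beta)=\lim_{L\to\infty}{\rm Tr}\,e^{-\beta H}/Z_0$.

**Result 1.** *There are a constant $E_\infty$ and a finite list of entries $(R_i,\lambda_i,\delta_i)$ with the following property. As $L\to\infty$, the eigenvalues of $h_L=(L/2\pi)(H-E_\infty)$, with their multiplicities and quantum numbers, converge to those of $L_0-D/24$ on*

$$\bigoplus_iR_i\otimes F_{\lambda_i,\delta_i}. \tag{6}$$

*Each $R_i$ is an irreducible representation of $\mathfrak g$ that costs no energy, and its channel charges equal $N\delta_i/\pi$ mod 1. Furthermore,*

$$g\equiv\lim_{\beta\to\infty}z(\beta)e^{\beta E_\infty}=\sum_i\dim R_i\;d_{\lambda_i}. \tag{7}$$

We shall see that the generators of the $R_i$ are the limits of the local operators

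$$Q(X)=X_{\rm imp}-i\,[V,\mathcal N[xX]]. \tag{8}$$

### A. Crossed channel

We first represent the impurity by an operator on the thermal circle, as in the theory of chiral defects [7,8]. What we need in addition is a bound on this operator that is uniform in $V$.

Allow a real twist, $\psi(x+L)=-e^{2\pi iw}\psi(x)$, with the vacuum energy chosen as in (iii). Put $t=2\pi\beta/L$ and $\zeta=x+i\tau$. On the infinite line the propagator is $C(\zeta)=i/[2\beta\sinh(\pi\zeta/\beta)]$. This is also the vacuum propagator, ordered in $x$, of

$$\tilde\psi(\zeta)=\beta^{-1/2}\sum_rb_re^{-2\pi r\zeta/\beta},\qquad \tilde\psi^\dagger(\zeta)=i\beta^{-1/2}\sum_rb_r^\dagger e^{2\pi r\zeta/\beta},$$

where the $b_r$, $r\in\mathbb Z+\frac12$, act on a second copy of $F$ with currents $\tilde J_n$. Summing over images gives the propagator on the ring,

$$C_L-C=\frac i\beta\sum_{r>0}\left[\frac{e^{2\pi r\zeta/\beta}}{1+q^{-r}e^{-2\pi iw}}-\frac{e^{-2\pi r\zeta/\beta}}{1+q^{-r}e^{2\pi iw}}\right]. \tag{9}$$

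The right side is the average of $:\!\tilde\psi(\zeta)\tilde\psi^\dagger(0)\!:$ with weight $q^{L_0}e^{-2\pi i\tilde J_0(w)}$.

Let $Y$ be a time-ordered product of even local operators at imaginary times, and let $\|Y\|$ be the product of their norms. Expand ${\rm Tr}(e^{-\beta H}Y)$ in $V$ and take the impurity trace. In each term, contract some pairs of fields with $C$ in all possible ways, and replace the remaining fields by a normal-ordered product of $\tilde\psi,\tilde\psi^\dagger$. Call the result $\mathcal D(Y)$. Wick's theorem and (9) give, order by order,

$${\rm Tr}(e^{-\beta H}Y)={\rm Tr}_F\big[\mathcal D(Y)\,q^{L_0-D/24}e^{-2\pi i\tilde J_0(w)}\big]. \tag{10}$$

Now consider $\langle\alpha|\mathcal D(Y)|\gamma\rangle$ between occupation-number states. Replace each $b_r$ occurring in these states by

$$\beta^{-1/2}\int_0^\beta d\tau\int dx\,\xi(x)\,e^{2\pi r\zeta/\beta}\,\psi(x,\tau), \tag{11}$$

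and similarly for $b_r^\dagger$. Here $\xi$ is a smooth bump of unit integral and width $\beta/|r|$. It lies just left of $-a$ for the modes of $\gamma$, and just right of $a$ for those of $\alpha$.

The operators (11) have the same contractions as the modes they replace. In particular, two on the same side have zero contraction, because their frequencies have the same sign. The matrix element is therefore $z$ times a thermal correlation function of the interacting system on the line. By Hölder's inequality for traces, such a function is bounded by the product of the operator norms. Hence

$$|\langle\alpha|\mathcal D(Y)|\gamma\rangle|\le z\,\|Y\|\prod_{r\in\alpha,\gamma}c_0|r|^{1/2}e^{2\pi|r|a/\beta}, \tag{12}$$

with an absolute constant $c_0$. The $n$th order obeys the same bound with $z$ replaced by ${\rm const}\cdot(\beta\|V\|)^n/n!$. This justifies the interchanges of sums and limits, so (10) is exact for $L>2a$. Separating the vacuum term gives

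$$\big|q^{D/24}{\rm Tr}(e^{-\beta H}Y)-\langle0|\mathcal D(Y)|0\rangle\big|\le z\,\|Y\|\,\epsilon\Big(\frac{L-2a}{\beta}\Big), \tag{13}$$

where $\epsilon(\ell)=\prod_{r>0}(1+c_0^2re^{-2\pi r\ell})^{2D}-1$ is $O(e^{-\pi\ell})$ at large $\ell$. No symmetry of $V$ has been used.

### B. Residual entropy

The decrease of the impurity entropy under renormalization was conjectured by Affleck and Ludwig and derived in field theory by Friedan and Konechny [13]. A lower bound for boundary flows has appeared recently [14]. We need an inequality that is exact at finite range $a$ and also controls local fluctuations.

Let $B$ be an even self-adjoint local operator. Let $z(\beta,y)$ belong to the interaction $V-yB/\beta$, and define for this interaction

$$\Phi=\ln z+\frac{\pi Da}{6\beta},\qquad \Gamma(B)=\int_0^1d\theta\,\cos2\pi\theta\,\langle B(\theta\beta)B(0)\rangle .$$

We claim that on the line

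$$\beta^2\partial_\beta^2\Phi(\beta,y)\ge y^2\,\Gamma(B)\ge0,\qquad \Phi(2\beta,0)\le2\Phi(\beta,0). \tag{14}$$

On a finite ring, let $\mathcal K=\beta H-yB$ have eigenvalues $\mathcal K_i$ and Gibbs weights $p_i$. With $\Delta_{ij}=\mathcal K_i-\mathcal K_j$,

$$\Gamma(B)=\sum_{ij}|B_{ij}|^2\,\frac{(p_j-p_i)\Delta_{ij}}{\Delta_{ij}^2+4\pi^2}. \tag{15}$$

The quantity $\beta^2\partial_\beta^2\ln{\rm Tr}\,e^{-\mathcal K}$ is the sum of the nonnegative terms $|(\beta H-\langle\beta H\rangle)_{ij}|^2(p_j-p_i)/\Delta_{ij}$. Since $\beta H_{ij}=yB_{ij}$ for $i\ne j$, we obtain

$$\beta^2\partial_\beta^2\ln{\rm Tr}\,e^{-\mathcal K}\ge y^2\,\Gamma(B). \tag{16}$$

The left side of (16) is dominated by the bulk. To remove the bulk, we place $M$ copies of the impurity at spacing $2a$ on a ring of length $2aM+\sqrt M$, and replace $B$ by $\sum_iB_i$. Chiral electrons induce no RKKY interaction [15], and here this takes an exact form. By Wick's theorem, the operator $\mathcal D$ of the array is the ordered product of those of the copies. Translation invariance in $\tau$ makes each $\mathcal D(1)$ commute with $L_0$, so the vacuum is its left and right eigenvector. The array on the line therefore has the partition function $z^M$. Since $\epsilon$ in (13) does not depend on the interaction,

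$$\ln{\rm Tr}\,e^{-\mathcal K}=M\Phi+o(M). \tag{17}$$

Also, $\Gamma(\sum B_i)$ differs from its value on the line by $O(M^2e^{-\pi\sqrt M/\beta})$.

On the line, the diagonal terms of $\Gamma(\sum B_i)$ give $M\Gamma(B)$. To remove the cross terms, rotate the $2D$ Majorana components of the fields in each copy by an independent random element of O($2D$). This leaves (17) and the diagonal terms unchanged. In a cross term, the left one of the two copies maps the vacuum to a state with $L_0=1$. Such states form the antisymmetric tensor representation of O($2D$), which has no invariant vector. The cross terms thus average to zero.

We now average (16) over the rotations, integrate against a nonnegative test function of $\beta$, divide by $M$, and let $M\to\infty$. This proves the first part of (14). The second follows from (17) and ${\rm Tr}\,e^{-2\beta H}\le({\rm Tr}\,e^{-\beta H})^2$.

Define $E_\infty=-\lim\Phi(\beta,0)/\beta$, which is finite because $V$ is bounded. By (14), $\Phi(\beta,0)+\beta E_\infty$ is convex, nonnegative and nonincreasing. So the limit $g$ exists, and for every $\beta$

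$$0\le\ln g\le2\ln z(\beta)-\ln z(2\beta)+\frac{\pi Da}{4\beta}. \tag{18}$$

By convexity, $\ln g$ is also the limit of the impurity entropy. Since $|\Phi(\beta,y)-\Phi(\beta,0)|\le|y|\,\|B\|$, the convex function $\Phi(\beta,y)+\beta E_\infty$ converges as well. Consequently

$$\int^\infty\frac{d\beta}{\beta}\,\Gamma(B)<\infty\qquad(y\ne0). \tag{19}$$

### C. Freezing of local operators

Hölder's inequality gives $|\partial_y\Gamma|\le2\|B\|^3$. Together with (19), this shows that at $y=0$ the average of $\Gamma(B)$ over a window $[\beta,(1+\eta)\beta]$ tends to zero for every $\eta>0$. We set $y=0$ from now on. Given $t>0$ and finitely many operators $B$, we can then choose $\beta=\beta_L$ such that

$$2\pi\beta_L/L\to t,\qquad\Gamma(B)\to0. \tag{20}$$

Let the factors of $Y$ have times $\theta_i\beta$, with fixed $\theta_i\in[0,\eta]$. We show that, along (20), every matrix element satisfies

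$$z^{-1}\big[\mathcal D(B(\theta\beta)Y)-\mathcal D(B(\theta'\beta)Y)\big]\to0,\qquad\eta<\theta,\theta'<1. \tag{21}$$

Use the representation (11), approximating the line by a sufficiently long ring with density matrix $\varrho$. At fixed times of the inserted fields, the correlation function is a value of

$${\rm Tr}\,(\varrho^{\kappa_0}B\varrho^{\kappa_1}B_1\cdots\varrho^{\kappa_n}B_n),\qquad\textstyle\sum\kappa_i=1,$$

where $B_1,\dots,B_n$ are the other factors. This function is analytic and uniformly bounded for ${\rm Re}\,\kappa_i>0$. When ${\rm Re}\,\kappa_0,{\rm Re}\,\kappa_1>1/4$, its derivative with respect to the position of $B$ is at most a constant times the Hilbert-Schmidt norm of $\varrho^{1/4}[\beta H,B]\varrho^{1/4}$. By (15), the square of this norm obeys

$$\sum_{ij}|B_{ij}|^2\Delta_{ij}^2\sqrt{p_ip_j}\le{\rm const}\cdot\Gamma(B)\to0 .$$

By Vitali's theorem the derivative tends to zero throughout the domain. In the limit, $B$ can therefore be moved freely between its two neighbors.

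An inserted field $O$ commutes with $B$ and $V$, and $\beta\|[H,O]\|$ stays bounded. The correlation function is thus uniformly Lipschitz in the scaled time of $O$, even when $O$ passes $B$. To carry $B$ across $O$, we shift $O$ slightly past it, move $B$, and shift $O$ back. The cost is arbitrarily small. Dominated convergence in the times of the inserted fields now gives (21).

### D. Kac-Moody towers

A gauge transformation removes the twist. Expanding the transformed $V$ in $x/L$ turns the scaled twisted Hamiltonian into

$$h_L(w)=h_L+K_0(w)-Q(w)+\tfrac12{\rm tr}\,w^2+O(1/L), \tag{22}$$

where the error is in operator norm and

$$K_n(X)=\mathcal N[e^{-2\pi inx/L}X]+X_{\rm imp}.$$

By (13) and the existence of $g$, ${\rm Tr}\,e^{-th_L(w)}$ stays bounded as $L\to\infty$ for every $t>0$ and real $w$. Its lower limit diverges as $t\to0$.

Let $\Psi_i$ be joint eigenvectors of $h_L$ and the diagonal charges, ordered by their energies $e_i$. The two trace bounds show that each $e_i$ and each charge stays bounded. Along a subsequence they all converge. We identify the Hilbert spaces through these bases and call the limiting Hamiltonian $h$. The upper bound also makes the tails of the traces uniformly small, so $e^{-t(h_L+K_0(w))}$ converges in trace norm. Along a further subsequence, $Q(X)$ has a weak limit $Q^\infty(X)$.

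Take $B=Q(X)$ and $Y=B(0)$ in (21). By (10) and (12),

$${\rm Tr}\big(e^{-(1-\theta)th}Q^\infty e^{-\theta th}Q^\infty\big)$$

is independent of $\theta$. Its second derivative is a sum of nonnegative terms, so

$$[h,Q^\infty(X)]=0. \tag{23}$$

The $K_n$ satisfy (1) exactly, as Affleck observed [2]. The invariance of $V$ gives

$$(h_L-e_i+n)K_n\Psi_i=n\,Q\Psi_i+O(1/L). \tag{24}$$

This bounds the part of $K_n\Psi_i$ away from the energy $e_i-n$, and makes its high-energy tail uniformly small. For $n>0$, the remaining components are $\langle K_{-n}\Psi_j,\Psi_i\rangle$ with $j<i$. Since

$$\|K_{-n}\Psi_j\|^2=\|K_n\Psi_j\|^2+n\,{\rm tr}X^2,$$

induction on $i$ bounds all these vectors. The $K_0$ act within eigenspaces of bounded weight. Hence all $K_n\Psi_i$ converge in norm along a subsequence, and (1) survives in the limit.

By (23) and (24), the limiting operator

$$J_n=K_n-Q^\infty$$

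lowers $h$ by exactly $n$. Insert $K_n=J_n+Q^\infty$ in (1) and sort the terms by the energy they transfer. Taking first $0,n,n',n+n'$ distinct, and then $n'=0$, we find that $Q^\infty$ represents $\mathfrak g$ and commutes with every $J_n$. The $J_n$ then satisfy (1).

By (i), the limit space is a sum of products $R\otimes(\text{tower})$, with $Q^\infty$ acting irreducibly on $R$. On each product,

$$h=L_0-D/24+\varepsilon, \tag{25}$$

where $L_0$ is the Sugawara operator and $\varepsilon$ is a constant still to be determined.

### E. Fusion rules

Let $\Pi(Q)$ be an invariant polynomial in the components of $Q$. Form $Y$ by placing its factors, in order, at distinct times $\theta_i\beta$ with $\theta_i\in[0,\eta]$. By (22) and (23), along (20),

$$e^{\beta E_\infty}{\rm Tr}(e^{-\beta H}Y)\to{\rm Tr}\big[\Pi(Q^\infty)e^{-th(w)}\big],\qquad h(w)=h+J_0(w)+\tfrac12{\rm tr}\,w^2 .$$

We compute the same quantity in the crossed channel. By Wick's theorem, commuting $\tilde J_n(X)$ with $\mathcal D(Y)$ varies each factor $B(\tau)$ of the perturbation series by

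$$e^{2\pi in\tau/\beta}\,[\mathcal N[e^{2\pi nx/\beta}X],B](\tau).$$

For $B=V$, invariance and (8) give

$$[\mathcal N[e^{2\pi nx/\beta}X],V]=[H,X_{\rm imp}]-\frac{2\pi in}{\beta}(Q-X_{\rm imp})+O(\beta^{-2}).$$

Integrating the first term by parts in $\tau$, we obtain for each matrix element

$$[\tilde J_n,\mathcal D(Y)]=2\pi in\int_0^1d\theta\,e^{2\pi in\theta}\,\mathcal D(Q(\theta\beta)Y)+\sum_ie^{2\pi in\theta_i}\mathcal D(Y_i)+O(z/\beta). \tag{26}$$

In $Y_i$, the $i$th factor $B$ is replaced by $[K_0(X),B]$.

Divide (26) by $z$. In the limit, the first term is $O(\eta)$ by (21). The second is $O(\eta)$ because invariance gives $\sum_iY_i=0$. Using (12), take a limit point of $\mathcal D(Y)/z$, first along (20) and then as $\eta\to0$. It commutes with all $\tilde J_n$, so it is a constant on each summand of (2). Equation (10) gives

$${\rm Tr}\big[\Pi(Q^\infty)e^{-th(w)}\big]=\sum_{m,\mu}c_{m,\mu}(t)\,\tilde\chi_\mu\tilde\phi_{m,\mu}, \tag{27}$$

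with $c_{0,0}=g$ when $\Pi=1$. This is Cardy's condition [1].

The part of (27) with given $m$ is a Fourier coefficient in the direction $w\propto1$, and it lies in a finite-dimensional space of functions. The form (27) is therefore preserved under bounded strong limits of $\Pi(Q^\infty)$. Since Casimir operators separate representations, it holds for the trace $Z^R(t,w)$ over all towers attached to one $R$.

The channel charges of $R$ differ by integers. Choose $\delta\in(-\pi/2N,\pi/2N]$ so that they equal $N\delta/\pi$ mod 1, and put $Z'(w)=Z^R(t,w+\delta/\pi)$. This function again has the form (27). Let $P_l$ be the matrix projecting on channel $l$. The total charge $K_0(P_1)$ is an integer, so $J_0(P_1)+N\delta/\pi$ is an integer too. Hence $Z'$ is invariant under

$$Z'(w)\mapsto e^{2\pi i\,{\rm tr}(wP_1)-2\pi^2N/t}\,Z'(w+2\pi iP_1/t).$$

The free character is also invariant. The map acts only on $v$ and lowers $m$ by $N$, so it sends $\tilde\phi_{m,\mu}$ to $\tilde\phi_{m-N,\mu}$. The coefficients of $Z'$ thus depend on $\mu$ alone. As $\mathsf S$ is invertible, (4) yields

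$$Z^R(t,w)=\dim R\sum_\lambda n_\lambda^R(t)\,Z_\lambda(t,w-\delta/\pi). \tag{28}$$

The tower $W_\lambda\otimes U_{0,0}$ occurs once in $F_\lambda$ and in no other $F_{\lambda'}$. Comparing its coefficient with (25), we find $n^R_\lambda(t)=\sum e^{-t\varepsilon}$, summed over the towers of this type attached to $R$. The vacuum coefficient of (27) then reads

$$g=\sum_{R,\lambda}\dim R\;d_\lambda\,n_\lambda^R(t)\qquad\text{for all }t>0.$$

This is a sum of exponentials with coefficients at least 1. It can be constant only if it has finitely many terms, all with $\varepsilon=0$. So the $n_\lambda^R$ are nonnegative integers, and (28) proves (6) and (7) along the subsequence.

It remains to remove the subsequence. By (7), the number of entries and their dimensions are at most $g$. The only continuous parameters are the total charges $Q_i$ of the $R_i$. For $B=Q(1)$, the limit $t\to0$ of (13) gives

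$$\lim_{\beta\to\infty}z(\beta,y)e^{\beta E_\infty}=\sum_i\dim R_i\,d_{\lambda_i}e^{yQ_i}.$$

The left side exists by Sec. III B, so it fixes the possible $Q_i$. Only finitely many limiting spectra can therefore occur. The traces ${\rm Tr}\,e^{-t(h_L+K_0(w))}$ are continuous in $L$, so their set of limit points is connected. It is thus a single point, which completes the proof of Result 1.

### F. Local Fermi liquid

For $k=1$, the ratio $\mathsf S_{\lambda\mu}/\mathsf S_{0\mu}$ is an $N$th root of unity raised to the power $m$. Fusion then only shifts $\delta$ by a multiple of $\pi/N$. Every symmetric single-channel impurity thus has the FSS of phase-shifted free electrons, apart from decoupled degeneracies. For $N=2$ each entry has the levels

$$\tfrac14(m-2\delta/\pi)^2+S_z^2+\text{integers}.$$

This is the form found in Ref. [4] for the integrable Anderson model.

## IV. Finite-Size Spectrum of the Multi-Channel Kondo Model

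We now take $N=2$ and

$$V=J\,\mathbf S\cdot\mathbf s_0,\qquad \mathbf s_0=\tfrac12\sum_lc_l^\dagger\boldsymbol\sigma c_l,\qquad c_A=\psi_A(f),\qquad J>0. \tag{29}$$

The form factor $f$ is smooth, real, even, normalized and supported in $|x|<a$. We assume that the density of states $\rho=|\int f\,dx|^2/2\pi$ is nonzero. Put $S'=|k/2-S|$.

**Result 2.** *For every $k$, $S$ and $f$ there is $J_0>0$ with the following property. Suppose that $4S\le k$ and $J<J_0$, or that $4S\ge k$ and $J>1/J_0$. Then (6) has one entry, with $\delta=0$ and $\lambda=\min(S,k/2)$. The multiplet $R$ is a neutral flavor singlet of spin $S-\lambda$.*

Explicitly, the levels are

$$E=E_\infty-\frac{\pi k}{6L}+\frac{2\pi}{L}\left[\frac{m^2}{4k}+\frac{\tilde j(\tilde j+1)}{k+2}+\Delta_f+n\right]+o(1/L), \tag{30}$$

$$\tilde j=|j-\lambda|,\ |j-\lambda|+1,\ \dots,\ \min(j+\lambda,\,k-j-\lambda).$$

Here $m$, $j$ and $\Delta_f$ are the charge, spin and flavor dimension of a free-electron tower in (2), and $n$ is the descendant level.

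To prove this we constrain the list of Result 1 in three ways. We write $S_*=S$ at weak coupling and $S_*=S'$ at strong coupling.

### A. Bound on the degeneracy

In both regimes,

$$g\le2S_*+1. \tag{31}$$

The values allowed by (7) are discrete, so it suffices to prove this up to $o(1)$. At weak coupling, $|\ln z-\ln(2S+1)|\le\beta\|V\|$, and we use (18) with $\beta=J^{-1/2}$.

At strong coupling we follow the picture of Nozières and Blandin [3]. In the lowest level of $V$, the orbital $f$ holds $k$ electrons of total spin $k/2$, coupled with the impurity to spin $S'$. Let $P$ project on this level, and let $E_V$ be its energy. As $J\to\infty$ at fixed $L$, the eigenvalues of $H-E_V$ increase to those of $PH_0P$. This operator describes a free spin $S'$ and free electrons orthogonal to $f$.

Their one-particle levels $e$ interlace the momenta $p$. Near zero they solve $\sum_p|\hat f(p)|^2/(e-p)=0$. Since $|\hat f|^2$ is even and nonzero at the origin, $Le/2\pi$ tends to the integers as $L\to\infty$.

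Evaluate (18) on a ring with $L=\ell\beta$. By (13), the error is exponentially small in $\ell$, uniformly in $J$. Letting $J\to\infty$ and then $\beta\to\infty$ gives

$$\ln(2S'+1)+2k\Big(\sum_{r\in\mathbb Z}-\sum_{r\in\mathbb Z+1/2}\Big)\ln\Big(1+\frac1{\cosh(2\pi r/\ell)}\Big).$$

The difference of the two sums vanishes as $\ell\to\infty$, by Poisson summation. This proves (31).

### B. Residual moment

We show that every $R_i$ is a flavor singlet and that $\delta_i$ tends to zero in either limit of $J$. For $2S<k$ we also show that its spin obeys

$$s_i<S_*. \tag{32}$$

An eigenvalue of $Q^\infty(X)$ is the expectation of $Q(X)$ in a limit of states of excitation energy $O(1/L)$. Such a limit is a ground state $\Omega$ on the line, so we may take $H\ge0$ and $H\Omega=0$. We evaluate the expectation by a displaced-charge formula of Langreth's type [16].

Let $\mathcal G_A(i\omega)$ be the one-particle Green operator of species $A$, and let $\mathcal G_0=(i\omega-p)^{-1}$. Their expectations in $f$ are denoted by $G_A$ and $G_0=1/(i\omega-\Delta)$. The equations of motion give

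$$\mathcal G_A=\mathcal G_0+\mathcal G_0|f\rangle T_A\langle f|\mathcal G_0,\qquad T_A=(G_A-G_0)/G_0^2 .$$

The function $G_0$ is imaginary and odd, with $G_0(\pm i0)=\mp i\pi\rho$. The spectral representation gives $|\omega|\,\|\mathcal G_Af\|^2\le|{\rm Im}\,G_A|$. Since $\mathcal G_Af=(G_A/G_0)\mathcal G_0f$, it follows that $|G_A|\le|G_0|$. In particular $\mathcal G_A$ has no pole at $\omega=0$, and the one-particle density matrix is $\frac12+\int\mathcal G_A\,d\omega/2\pi$, with a symmetric cutoff.

The interaction involves only $f$. In (8) we may therefore replace $x$ by $x_f=|xf\rangle\langle f|+|f\rangle\langle xf|$. Stationarity then allows us to replace $-V$ by $H_0$. This leaves the one-body operator $\Theta=i[p,x_f]$, which satisfies

$${\rm tr}\,\Theta={\rm tr}\,\Theta\mathcal G_0=0,\qquad\langle f|\mathcal G_0\Theta\mathcal G_0|f\rangle=-G_0' .$$

A prime denotes $d/d(i\omega)$. For diagonal $X$ we thus have $\langle Q(X)\rangle=\langle X_{\rm imp}\rangle+\sum_AX_{AA}\,\delta N_A$, where

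$$\delta N_A=-\int\frac{d\omega}{2\pi}\,G_0'T_A=\langle c_A^\dagger c_A\rangle-\frac12-\int\frac{d\omega}{2\pi}\,\Delta'G_A. \tag{33}$$

Both $G_0'$ and $\Delta'$ are even and $O(1/(1+\omega^2))$. Their integrals over $d\omega/2\pi$ are $\rho$ and $1/(\pi^2\rho)$, respectively.

At weak coupling, the equations of motion give $T_A=\frac12J\sigma_A\langle S^z\rangle+O(J^2/|\omega|)$, with $\sigma_A=\pm1$. For $|\omega|<J^2$ we use instead that $T_A$ is bounded. Hence

$$\langle Q(\sigma^z/2)\rangle=(1-kJ\rho/2)\langle S^z\rangle+o(J),\qquad\langle Q(P_l)\rangle=o(J). \tag{34}$$

At strong coupling, let $O$ be a matrix unit taking an excited state of $V$ to its lowest level. The ground-state inequality $\langle O^\dagger[H,O]\rangle\ge0$ gives $\|O\Omega\|\le{\rm const}\cdot\|[H_0,O]\|/J$. Thus $\|(1-P)\Omega\|=O(1/J)$.

Put $\Lambda=(1-P)/(V-E_V)$ and $B=\Lambda c_A^\dagger P$. Since $[V,B]=c_A^\dagger P$, we have $c_A^\dagger\Omega=HB\Omega+O(1/J)$, and so

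$$(i\omega-H)^{-1}c_A^\dagger\Omega=-B\Omega+(i\omega-H)^{-1}\,O\big((1+|\omega|)/J\big).$$

Use this relation on both sides of the resolvent, and treat holes in the same way. We obtain

$$G_A=-\alpha_A^++\alpha_A^-+O\Big(\frac{(1+|\omega|)^2}{|\omega|J^2}\Big),$$

$$\alpha_A^+=\langle Pc_A\Lambda c_A^\dagger P\rangle,\qquad\alpha_A^-=\langle Pc_A^\dagger\Lambda c_AP\rangle .$$

We insert this in (33) for $J^{-2}<|\omega|<J$, and use $|G_A|\le|G_0|$ elsewhere. The result is $\langle Q(P_l)\rangle=O(1/J)$ and

$$\langle Q(\sigma^z/2)\rangle=\langle S'^z\rangle+\frac1{2\pi^2\rho}\sum_A\sigma_A(\alpha_A^+-\alpha_A^-)+o(1/J), \tag{35}$$

where $S'^z=P(S^z+s_0^z)P$.

We need the sign of the correction for $2S<k$. Adding an electron gives electron spin $(k-1)/2$ and total spin $S'\pm\frac12$, with excitation energies $E_+>E_->0$ proportional to $J$. By the Wigner-Eckart theorem, these two levels contribute $\pm\gamma_\pm S'^z$ to $\sum_A\sigma_APc_Ac_A^\dagger P$, with $\gamma_\pm\ge0$. The total is

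$$-2Ps_0^zP=-\frac{k+2}{S'+1}\,S'^z,$$

so $\gamma_->\gamma_+$. The coefficient in $\sum_A\sigma_A\alpha_A^+=(\gamma_+/E_+-\gamma_-/E_-)\langle S'^z\rangle$ is therefore negative. Holes contribute equally to (35), by particle-hole symmetry. Hence

$$\langle Q(\sigma^z/2)\rangle=(1-\kappa/J)\langle S'^z\rangle+o(1/J),\qquad\kappa>0. \tag{36}$$

All the error terms are uniform in the ground state, so (34) and (36) prove (32). The channel charges of each $R_i$ are small and differ by integers, so they are equal. Thus $R_i$ is a flavor singlet and $\delta_i$ is small.

### C. Ordering of levels

Consider the two sectors in which all channel charges equal 0, or all equal 1. For every $J>0$, their lowest levels contain a flavor singlet of spin $S$ and $S'$, respectively. We use the argument of Lieb and Mattis [17].

Keep finitely many momenta, and perturb $\hat f$ slightly so that it vanishes at none of them. Tridiagonalization turns each species into an open chain that starts at $f$. In each channel, order the up-spin sites toward the impurity and then the down-spin sites away from it. A spin flip is then a nearest-neighbor hop and has no fermionic sign. A choice of phases makes all off-diagonal matrix elements nonpositive. They connect all configurations with given channel charges and total $z$ spin.

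By the Perron-Frobenius theorem, the lowest state of smallest nonnegative total $z$ spin is unique. Its spin and flavor representation therefore do not depend on $J$, and we read them off as $J\to0$. In the first sector the state is the Fermi sea with the free impurity. In the second there are $k$ extra electrons at momentum $\pi/L$. First-order perturbation theory selects their flavor singlet of spin $k/2$, coupled to total spin $S'$. The statement survives the removal of the truncation, since $V$ is approximated in norm and the truncated states form a core.

Now locate these two states in (6). Being lowest in their sectors, they are annihilated by the positive modes of the spin currents and of the diagonal $u(k)$ currents. Being flavor singlets, they are then annihilated by all positive modes. In (2), the flavor-singlet towers of charge $0$ and $k$ have spin $0$ and $k/2$. Fusion turns these spins into $\lambda_i$ and $k/2-\lambda_i$.

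Every entry contains these two towers, and its phase shift is small. Since $j(j+1)/(k+2)$ increases with $j$, the first state lies in entries with the smallest $\lambda_i$, and the second in entries with the largest. Addition of angular momenta gives two such entries whose residual spins $s_-$ and $s_+$ satisfy

$$|\lambda_{\min}-S|\le s_-,\qquad|k/2-\lambda_{\max}-S'|\le s_+. \tag{37}$$

### D. Selection of the fixed point

Suppose first that $2S\ge k$. Then (37) gives $s_-\ge S-\lambda_{\min}\ge S'$. With (7) and (31), this leaves one entry, with $\lambda=k/2$ and residual spin $S'$.

Now let $2S<k$, and put $n=2S_*$. In both regimes $2n\le k$. Write

$$[x]=\frac{\sin(\pi x/(k+2))}{\sin(\pi/(k+2))},\qquad d_\lambda=d_{k/2-\lambda}=[2\lambda+1].$$

Each of the two entries in (37) satisfies $|\lambda-S|\le s<S_*$. Suppose that $s>0$. Then $n\ge2$, and $b=n-2s$ satisfies $0<b<n$ and $b\le2\lambda\le k-b$. Hence $d_\lambda\ge[b+1]$.

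Since $[n+1]$ increases with $k$,

$$[n+1]\ge\frac1{\sin(\pi/(2n+2))}\ge1+\frac n2\qquad(n\ge2).$$

The last step is an equality for $n=2$, and follows from $\sin x<x$ for $n\ge3$. Strict concavity of $[x]$ now gives $[b+1]>1+b/2$. Therefore

$$g\ge(2s+1)\,d_\lambda>(2s+1)(1+b/2)\ge n+1,$$

which contradicts (31).

Thus $s_-=s_+=0$, and (37) forces $\lambda_i=S$ for all entries. We have $2d_S=2[n+1]>n+1$, using $[2]\ge\sqrt2$ when $n=1$. So (31) admits only one entry, with $\dim R=1$.

Finally, the particle-hole transformation commutes with $H$ and reverses $Q(1)$. With a single entry, the charge of $R$ must vanish, so $\delta=0$. This completes the proof of Result 2. In the overscreened case the residual entropy is

$$\ln g=\ln\frac{\sin[\pi(2S+1)/(k+2)]}{\sin[\pi/(k+2)]}. \tag{38}$$

To compare with Ref. [4], note from (4) that fusion with $k/2$ equals a phase shift $\pi/2$. The spectrum (30) is therefore that of periodic free electrons fused with spin $p/2=k/2-S$. Ref. [4] describes the case $p=1$ in this form.

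## V. Summary

We have shown that the FSS of any local SU($N$)×U($k$)-symmetric impurity converges, at any coupling, to a finite sum of fusion spectra. The main step is inequality (14), obtained from an array of impurities. It forces local operators to freeze at the scale $1/L$, and the Kac-Moody towers and Cardy's condition follow. For the multi-channel Kondo model we have identified the limit with the Affleck-Ludwig spectrum for every $k$ and $S$, on an interval of couplings.

The proofs assume a linear dispersion and smooth form factors of finite range. They give no rate of convergence and no explicit value of $J_0$. For couplings outside the intervals of Result 2, including weak coupling with $4S>k$, the fusion form (6) is proved, but its entries are not determined here.
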